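\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{float,algorithm,algorithmic}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Gaussian elimination with polynomial growth by sequential volume sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Given any invertible $n\times n$ matrix, we consider the problem of ordering its rows so that the growth factor of Gaussian elimination is polynomial in $n$. The worst-case growth is exponential for partial pivoting, and quasi-polynomial for rook and complete pivoting. Shah and Urschel have recently shown that an order with growth $O(n^2)$ always exists, by an argument that gives no efficient way to find it. We show that such an order can be found in randomized polynomial time. Our first result concerns two nested subspaces: an explicit procedure enlarges a volume sample for the smaller one into an exact volume sample for the larger one, and discards no point. Our second result is a row pivoting rule built on this procedure, such that: i) the $k$th pivot is chosen by looking only at the first $k$ columns, and ii) the expected square of the growth factor is at most $(n+1)^4/6$, for every matrix. The rule takes $O(n^4)$ operations. A blockwise variant retains polynomial growth with $O(n^{3+\varepsilon})$ operations for any fixed $\varepsilon>0$, and has growth $O(n^{7/3})$ with $O(n^3)$ operations if fast matrix multiplication is used. Finally we construct pivot sequences for the LU, QR and Cholesky factorizations that satisfy the low-rank error bounds of volume sampling at every rank.
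\end{abstract}

\section{Introduction}
\noindent
Let $A$ be an invertible $n\times n$ matrix over $\K\in\{\mathbb R,\mathbb C\}$. Gaussian elimination with row pivoting chooses an order $x^1,\ldots,x^n$ of the rows, and factors the reordered matrix as $LU$, with $L$ unit lower triangular and $U$ upper triangular. The effect of rounding errors is governed by the \emph{growth factor}
\begin{equation}
\label{eq:growth}
g:=\max\left\{\|L\|_{\max},\ \frac{\|U\|_{\max}}{\|A\|_{\max}}\right\},
\end{equation}
where $\|\cdot\|_{\max}$ is the largest modulus of an entry, see \cite{W,H,SU}. The purpose of pivoting is to keep $g$ small. This paper answers the following question in the affirmative.
\begin{quote}
\emph{Is there a pivoting strategy, possibly randomized, that runs in polynomial time and has polynomial growth on every invertible matrix?}
\end{quote}

The classical strategies do not have this property. Partial pivoting can give $g=2^{n-1}$. Complete and rook pivoting, which also exchange columns, satisfy bounds of the form $n^{O(\log n)}$ \cite{W,F,BEU}, and were long expected to have polynomial growth. Shah and Urschel \cite{SU} have shown that both can reach $n^{\Omega(\log n)}$. They have also ruled out the natural randomized candidate: if the pivot is drawn with probability proportional to a fixed power of its modulus, the growth can be $e^{\Omega(n/\log n)}$ with high probability. On the positive side, they proved that a row order with $g=O(n^2)$ exists for every matrix, although finding the best order is NP-hard. Their existence result is recalled in Theorem~\ref{thm:old}. To our knowledge, no bound better than $n^{O(\log n)}$ was known for any polynomial-time strategy, with or without column exchanges. Multiplication by a random orthogonal matrix also controls the growth, see \cite{U}, but then the matrix being factored is no longer a permutation of $A$.

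Our problem is related to the work of Migliorati \cite{M} on weighted least squares in nested spaces, where every basis function receives its own samples and no sample is ever thrown away. A pivot order is the extreme case of such a scheme, with a single sample per column. We show how to realize this case for two spaces (Theorem~\ref{thm:coupling}), and then for the whole sequence of column spaces (Theorem~\ref{thm:main}).

The paper is organized as follows. Section~\ref{sec:motiv} explains the construction. Section~\ref{sec:prev} collects known facts on volume sampling, and Section~\ref{sec:novel} contains Theorem~\ref{thm:coupling} and its proof. The pivoting rule is analysed in Section~\ref{sec:nested}, and its cost is reduced in Section~\ref{sec:algos}. Section~\ref{sec:lowrank} deals with low-rank approximation, and Section~\ref{sec:concl} with what remains open. The algorithms are listed in the appendix.

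\subsection{Motivations and outline of the main results}
\label{sec:motiv}
\noindent
View the columns $a_1,\ldots,a_n$ of $A$ as functions on the set $X$ of row indices. Let $V_k:=\spn\{a_1,\ldots,a_k\}$, and let $\psi_1,\ldots,\psi_n$ be the orthonormal basis obtained from the columns by the Gram--Schmidt process. The first $k$ steps of elimination subtract from each column its interpolant in $V_k$ at the points of
$$
S_k:=\{x^1,\ldots,x^k\}.
$$
For a single $k$, good points are obtained by \emph{volume sampling}, that is, by drawing $S_k$ with probability proportional to the squared modulus of the corresponding minor of the first $k$ columns. The difficulty is that the sets $S_k$ have to be nested.

In \cite{M}, nestedness is obtained by attaching to each $\psi_k$ a prescribed number $\tau$ of independent samples with distribution $\chi_k:=|\psi_k|^2$. Taken alone, the samples attached to one $\psi_k$ estimate the Gramian matrix with a bias. With the right weights these biases add up to zero, because of an identity that holds pointwise. Hence, when the space grows, the old samples can all be kept. Stability requires $\tau$ of order $\log n$. With $\tau=1$, independent draws may not even give distinct rows.

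Our rule has a similar structure with $\tau=1$, but the draws are dependent. Our pivot $x^k$ has distribution exactly $\chi_k$, and $S_k$ is an exact volume sample for every $k$. The proof is again a cancellation of biases. To pass from $S=S_{k-1}$ to $S'=S_k$, we inspect the rows one at a time, and give each inspected row $x$ the same status in $S'$ as it has in $S$. Given the previous inspections, this puts $x$ in $S'$ with some probability $p_x$, whereas the correct probability is some $q_x\geq p_x$. The resulting relative error in the probability of an outcome $S'=T$ is
$$
-\frac{q_x-p_x}{q_x(1-q_x)}\,\bigl(\one_T(x)-q_x\bigr).
$$
We therefore choose the row to be inspected at random, with weights
\begin{equation}
\label{eq:weights}
w(x):=\frac{q_x(1-q_x)}{q_x-p_x}.
\end{equation}
The average error is then a multiple of $\sum_x(\one_T(x)-q_x)$. This sum vanishes for every possible $T$, since all outcomes have the same cardinality. The consequences are the following.
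\begin{itemize}
\item {\bf Polynomial growth in polynomial time.} A row order with $g\leq(n+1)^2$ is found with $O(n^4)$ operations on average (Theorem~\ref{thm:main}).
\item {\bf Cubic cost.} Polynomial growth can be obtained with $O(n^{3+\varepsilon})$ operations, and with $O(n^3)$ operations using fast matrix multiplication (Theorem~\ref{thm:fast}).
\item {\bf One pivot sequence for all ranks.} If columns are exchanged as well, then for every $k$ the root mean square error after $k$ steps is within a factor $k+1$ of the best rank-$k$ error in the Frobenius norm (Theorem~\ref{thm:lowrank}).
\end{itemize}

\paragraph{Comparison with \cite{SU} and with earlier couplings.}
The idea of pivoting along nested volume samples, and the resulting moment bounds for $L$ and $U$, are due to \cite{SU}. There the nested samples are obtained from the stochastic domination theorem of Lyons \cite{L} and from Strassen's theorem, which amounts to solving a flow problem on exponentially many subsets. The related couplings in \cite{FM,PP} are also existence statements. What is new here is an explicit coupling that can be sampled efficiently. Two ingredients of its proof have precedents. Feder and Mihail \cite{FM} used the constant cardinality to find a favourable coordinate on which to condition in their inductive proof of negative association. The use of conditioned measures as a martingale is familiar from localization arguments, see \cite{CE}.

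\paragraph{Notation and model of computation.}
We write $[k]:=\{1,\ldots,k\}$, and $\|\cdot\|$, $\|\cdot\|_F$ for the Euclidean and Frobenius norms. The submatrix of $B$ with rows in $S$ and columns in $T$ is $B[S,T]$, and $B[S]$ keeps all the columns. An empty determinant equals one. Arithmetic is exact. An arithmetic operation, a comparison, and the draw of a uniform random number each count as one operation. For the bit model see Remark~\ref{rem:bits}.

\section{Volume sampling for a given pair of spaces}
\subsection{Previous results}
\label{sec:prev}
\noindent
Let $X$ be a set with $n$ elements, and let $V\subseteq\K^X$ be a subspace of dimension $k$. If the columns of $B$ form a basis of $V$, define
\begin{equation}
\label{eq:vol}
\mu_V(S):=\frac{|\det B[S]|^2}{\det(B^*B)},\qquad S\subseteq X,\quad |S|=k.
\end{equation}
This does not depend on the basis, and is a probability measure by the Cauchy--Binet formula. It is known as volume sampling, or as the determinantal measure of $V$. The next two lemmas are known, see \cite{L} for the first and \cite{AB,DW,SU} for the second. We include their short proofs.

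For $x\in X$ let $v^\circ$ be the restriction of $v$ to $X\setminus\{x\}$, and set
$$
V/x:=\{v^\circ: v\in V,\ v(x)=0\},\qquad V\backslash x:=\{v^\circ:v\in V\}.
$$

\begin{lemma}
\label{lem:cond}
Let $S\sim\mu_V$, and let $P$ be the orthogonal projection onto $V$. Put $p:=P_{xx}$ and $z:=(Pe_x)^\circ$, and let $P^\circ$ be $P$ without its row and column $x$. Then:
\begin{enumerate}
\item[{\rm (i)}] $\Pr(x\in S)=p$;
\item[{\rm (ii)}] if $p>0$, the law of $S\setminus\{x\}$ given $x\in S$ is $\mu_{V/x}$, and the projection onto $V/x$ is $P^\circ-zz^*/p$;
\item[{\rm (iii)}] if $p<1$, the law of $S$ given $x\notin S$ is $\mu_{V\backslash x}$, and the projection onto $V\backslash x$ is $P^\circ+zz^*/(1-p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $p=0$, all the elements of $V$ vanish at $x$, $z=0$, and the claims are clear. Otherwise take an orthonormal basis $B=(v_1,\ldots,v_k)$ of $V$ with $v_1=Pe_x/\sqrt p$. Then $v_1(x)=\sqrt p$, and $v_2,\ldots,v_k$ vanish at $x$. So $v_2^\circ,\ldots,v_k^\circ$ is an orthonormal basis of $V/x$. For any $k$-set $T\ni x$, expansion along row $x$ gives $\mu_V(T)=p\,\mu_{V/x}(T\setminus\{x\})$. This proves (i) and the first part of (ii).

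The vector $v_1^\circ=z/\sqrt p$ has squared norm $1-p$ and is orthogonal to $V/x$. If $p<1$, adjoining $v_1^\circ/\sqrt{1-p}$ gives an orthonormal basis of $V\backslash x$, whence $\mu_V(T)=(1-p)\mu_{V\backslash x}(T)$ for $T\not\ni x$. Both formulas for the projections follow from $P^\circ=\sum_i v_i^\circ(v_i^\circ)^*$.
\end{proof}

If $\mu_V(S)>0$, every $u\in\K^X$ has a unique interpolant $I_Su\in V$ that agrees with $u$ on $S$. We write $I_Su=\sum_{x\in S}u(x)\ell_{S,x}$, where the $\ell_{S,x}\in V$ are the Lagrange functions, and set
$$
\Theta(S):=\sum_{x\in S}\sum_{y\notin S}|\ell_{S,x}(y)|^2 .
$$
Since $\sum_{x\in S}\|\ell_{S,x}\|^2=k+\Theta(S)$, the Cauchy--Schwarz inequality gives
\begin{equation}
\label{eq:ext}
\|v\|^2\leq\bigl(k+\Theta(S)\bigr)\,\|v|_S\|^2,\qquad v\in V.
\end{equation}

\begin{lemma}
\label{lem:moments}
If $S\sim\mu_V$, then $\E\,\Theta(S)\leq k(n-k)$, and for any $u\in\K^X$
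\begin{equation}
\label{eq:interp}
\E\|u-I_Su\|^2\leq(k+1)\dist(u,V)^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $B$ be an orthonormal basis of $V$, and let $B':=(B,u)$. For $x\in S$ and $y\notin S$, Cramer's rule and the Schur complement formula give
$$
|\ell_{S,x}(y)|^2=\frac{\mu_V((S\setminus\{x\})\cup\{y\})}{\mu_V(S)},
\qquad
|(u-I_Su)(y)|^2=\frac{|\det B'[S\cup\{y\}]|^2}{\mu_V(S)}.
$$
Multiply by $\mu_V(S)$ and sum. In the first sum each $k$-set appears in the numerator at most $k(n-k)$ times. In the second each $(k+1)$-set appears at most $k+1$ times, and the squared minors of $B'$ add up to $\det(B'^*B')=\dist(u,V)^2$.
\end{proof}

The following result is stated for comparison, and is not used in our proofs.

\begin{theorem}[\cite{SU}]
\label{thm:old}
For any invertible $A\in\mathbb R^{n\times n}$ there exists a random order of the rows such that $S_k\sim\mu_{V_k}$ for all $k$. It satisfies $\E(g^2)\leq n^4/6+O(n^3)$.
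\end{theorem}

\subsection{Novel results}
\label{sec:novel}
\noindent
The construction uses only two properties of the measures \eqref{eq:vol}, which we now isolate. Let $\mu,\nu$ be probability measures on the subsets of $X$. For $C\subseteq D\subseteq X$, call $(D,C)$ \emph{possible} if the event $\{T:T\cap D=C\}$ has positive probability under both measures. In that case let $\mu^{D,C}$ and $\nu^{D,C}$ be the measures conditioned on this event, and set
\begin{equation}
\label{eq:marg}
p_x:=\mu^{D,C}\{T:x\in T\},\qquad q_x:=\nu^{D,C}\{T:x\in T\},\qquad F:=\{x\in X:0<q_x<1\}.
\end{equation}
We say that $(\mu,\nu)$ is an \emph{ordered pair} if
\begin{enumerate}
\item[(a)] all the sets in the support of $\nu$ have the same cardinality;
\item[(b)] $p_x\leq q_x$ for every possible $(D,C)$ and every $x\in X$.
\end{enumerate}

Algorithm~\ref{algo:extend} takes an ordered pair and a set $S$ with $\mu(S)>0$. It starts from $D=\emptyset$, and at each iteration computes \eqref{eq:marg} with $C=S\cap D$. If $F$ is empty, it returns $S':=\{x:q_x=1\}$. Otherwise it adds one point of $F$ to $D$. This is the first $x\in F$ with $p_x=q_x$, in a fixed order of $X$, if there is one. If there is none, the point is drawn from $F$ with probabilities proportional to \eqref{eq:weights}. Every draw uses fresh randomness.

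\begin{theorem}
\label{thm:coupling}
For any ordered pair $(\mu,\nu)$ the following holds:
\begin{enumerate}
\item[{\rm (i)}] for any $S$ with $\mu(S)>0$, Algorithm~\ref{algo:extend} is well defined and stops after adding at most $n$ points to $D$;
\item[{\rm (ii)}] its output satisfies $S'\supseteq S$ and $\nu(S')>0$;
\item[{\rm (iii)}] if $S\sim\mu$, then $S'\sim\nu$.
\end{enumerate}
\end{theorem}
\begin{proof}
Proof of (i): we check that $(D,S\cap D)$ remains possible. The corresponding event contains $S$, so it has positive $\mu$-probability. When a point $x\in F$ is added to $D$, its $\nu$-probability is multiplied by $q_x$ or by $1-q_x$, and both are positive. By (b), the weights \eqref{eq:weights} are positive and finite whenever they are used. Finally $F\cap D=\emptyset$, so that $D$ grows at each iteration.

Proof of (ii): at the end all the $q_x$ belong to $\{0,1\}$. Hence $\nu^{D,C}$ is the point mass at $S'$, and $\nu(S')>0$. If $x\in S$, then $p_x\geq\mu^{D,C}(S)>0$. By (b) we get $q_x>0$, that is, $x\in S'$.

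Proof of (iii): let $H_j$ be the history of the first $j$ iterations, which lists the inspected points in order and records whether each belongs to $S$. Once the algorithm has stopped, the history is kept constant. The history determines $(D,C)$, and therefore the distribution of the next inspected point. Consequently, for any history $h$ and any set $T$,
$$
\Pr(S=T,\ H_j=h)=\mu(T)\,\one_{\{T\cap D=C\}}\,\kappa(h),
$$
where $\kappa(h)$, the product of the selection probabilities along $h$, does not depend on $T$. Thus, given $H_j$, the set $S$ has law $\mu^{D,C}$ and is independent of the next inspected point. If that point is $x$, it is found to belong to $S$ with probability $p_x$.

Fix $T\subseteq X$, and let $M_j:=\nu^{D,C}(T)$, with $(D,C)$ determined by $H_j$. We claim that
\begin{equation}
\label{eq:mart}
\E(M_{j+1}\mid H_j)=M_j .
\end{equation}
This is clear if the algorithm has stopped or if $M_j=0$, so assume neither. If the next inspected point is $x$, then
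\begin{align}
\E(M_{j+1}\mid H_j,x)
&=M_j\left(p_x\frac{\one_T(x)}{q_x}+(1-p_x)\frac{1-\one_T(x)}{1-q_x}\right)\nonumber\\
&=M_j\left(1-\frac{q_x-p_x}{q_x(1-q_x)}\bigl(\one_T(x)-q_x\bigr)\right),
\label{eq:bias}
\end{align}
as is seen by considering separately $x\in T$ and $x\notin T$. If the algorithm selects a point with $p_x=q_x$, this is \eqref{eq:mart}. Otherwise $x\in F$ has probability $w(x)/Z$, with $Z:=\sum_{y\in F}w(y)$, and averaging \eqref{eq:bias} gives
$$
\E(M_{j+1}\mid H_j)=M_j\left(1-\frac1Z\sum_{x\in F}\bigl(\one_T(x)-q_x\bigr)\right).
$$
Since $M_j>0$, the set $T$ is in the support of $\nu^{D,C}$. Hence $\one_T(x)=q_x$ for $x\notin F$, and by (a)
$$
\sum_{x\in F}\bigl(\one_T(x)-q_x\bigr)=|T|-\sum_{x\in X}q_x=0 .
$$
This proves \eqref{eq:mart}. Now $M_0=\nu(T)$, while $M_n=\one_{\{S'=T\}}$ by (i) and the proof of (ii). Therefore $\Pr(S'=T)=\E(M_n)=\nu(T)$.
\end{proof}

\begin{corollary}
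\label{cor:spaces}
Let $V\subseteq W\subseteq\K^X$ be subspaces. Then $(\mu_V,\mu_W)$ is an ordered pair. Given the two orthogonal projections and $S\sim\mu_V$, Algorithm~\ref{algo:extend} returns $S'\supseteq S$ with $S'\sim\mu_W$ in $O(n^3)$ operations.
\end{corollary}
\begin{proof}
Property (a) is clear. Let $(D,C)$ be possible, and apply Lemma~\ref{lem:cond} to the points of $D$ one at a time. On $X\setminus D$ the two conditioned measures are $\mu_{\tilde V}$ and $\mu_{\tilde W}$, where $\tilde V$ and $\tilde W$ arise from $V$ and $W$ by the same operations: $/x$ for $x\in C$, and $\backslash x$ for $x\in D\setminus C$. These operations preserve inclusion, so $\tilde V\subseteq\tilde W$. The projections $P,Q$ onto these spaces then satisfy $p_x=P_{xx}\leq Q_{xx}=q_x$ for $x\notin D$. For $x\in D$ we have $p_x=q_x$. This proves (b).

Each iteration reads the diagonals of $P$ and $Q$, and updates both matrices by the rank-one formulas of Lemma~\ref{lem:cond}. This takes $O(n^2)$ operations.
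\end{proof}

\begin{remark}
If $V=\{0\}$, then $p_x=0$ and $w(x)=1-q_x$. In this case Algorithm~\ref{algo:extend} is the reverse iterative volume sampling of Derezi\'nski and Warmuth \cite{DW}.
\end{remark}

\section{Pivoting with a nested sequence of spaces}
\label{sec:nested}
\noindent
We return to the matrix $A$ and to its column spaces $\{0\}=V_0\subset V_1\subset\dots\subset V_n=\K^X$. An order of the rows is \emph{admissible} if $A[S_k,[k]]$ is invertible for all $k$, which is the condition for the $LU$ factorization to exist. Let $I_k$ denote interpolation in $V_k$ at $S_k$, with $I_0=0$. Let $\ell_k\in V_k$ be the Lagrange function that equals one at $x^k$ and vanishes on $S_{k-1}$.

The Schur complement $A^{(k)}$ left after $k$ steps of elimination has columns $a_j-I_ka_j$, $j>k$, restricted to $X\setminus S_k$. The factors are read from the pivot row and the normalized pivot column:
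\begin{equation}
\label{eq:LU}
L_{ik}=\ell_k(x^i),\qquad U_{kj}=(a_j-I_{k-1}a_j)(x^k).
\end{equation}

Algorithm~\ref{algo:pivot} starts from $S_0=\emptyset$, and obtains $S_k$ from $S_{k-1}$ by running Algorithm~\ref{algo:extend} on the pair $(\mu_{V_{k-1}},\mu_{V_k})$. The pivot $x^k$ is the only element of $S_k\setminus S_{k-1}$.

\begin{theorem}
\label{thm:main}
For any invertible $A\in\K^{n\times n}$, the following holds:
\begin{enumerate}
\item[{\rm (i)}] Algorithm~\ref{algo:pivot} returns an admissible order in $O(n^4)$ operations, and chooses $x^k$ using only the first $k$ columns of $A$;
\item[{\rm (ii)}] for any $k=1,\ldots,n$ we have $S_k\sim\mu_{V_k}$ and $\Pr(x^k=x)=|\psi_k(x)|^2$;
\item[{\rm (iii)}] the elimination satisfies
$$
\E\|L\|_F^2\leq\frac{n^3+5n}{6},\qquad
\E\sum_{k=0}^{n-1}\|A^{(k)}\|_F^2\leq\frac{n^2(n+1)(n+2)}{6}\,\|A\|_{\max}^2,\qquad
\E(g^2)\leq\frac{(n+1)^4}{6};
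$$
\item[{\rm (iv)}] if the algorithm is repeated until $g\leq(n+1)^2$, the expected number of runs is at most $6/5$.
\end{enumerate}
\end{theorem}
\begin{proof}
Proof of (i) and (ii): the projection $P_k$ onto $V_k$ equals $P_{k-1}+vv^*/\|v\|^2$ with $v=a_k-P_{k-1}a_k$, and is computed in $O(n^2)$ operations. By Corollary~\ref{cor:spaces} and induction, step $k$ takes $O(n^3)$ operations and returns $S_k\supseteq S_{k-1}$ with law $\mu_{V_k}$. Moreover $\mu_{V_k}(S_k)>0$ by Theorem~\ref{thm:coupling}(ii), so the order is admissible. Since the sets are nested,
$$
\Pr(x^k=x)=\Pr(x\in S_k)-\Pr(x\in S_{k-1})=(P_k-P_{k-1})_{xx}=|\psi_k(x)|^2 .
$$

Proof of (iii): given (ii), the computation is essentially that of \cite{SU}. We have $\|\ell_k\|^2\leq1+\Theta(S_k)$, so \eqref{eq:LU} and Lemma~\ref{lem:moments} yield
$$
\E\|L\|_F^2\leq n+\sum_{k=1}^nk(n-k)=\frac{n^3+5n}6 .
$$
From \eqref{eq:interp} and $\|a_j\|^2\leq n\|A\|_{\max}^2$ we get $\E\|A^{(k)}\|_F^2\leq(k+1)(n-k)\,n\|A\|_{\max}^2$. Summation over $k$ gives the second bound. Every nonzero entry of $U$ is an entry of some $A^{(k)}$, and therefore
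$$
\E(g^2)\leq\frac{n^3+5n+n^2(n+1)(n+2)}6\leq\frac{(n+1)^4}6 .
$$

Proof of (iv): by Markov's inequality a run fails with probability at most $1/6$. The value of $g$ is found by carrying out the elimination.
\end{proof}

\begin{remark}
\label{rem:bits}
For rational $A$ the algorithm is polynomial in the bit model too. It uses no square roots. Every matrix that it stores is the orthogonal projection onto a space of the form $\{v|_{X\setminus D}:v\in V_k,\ v|_C=0\}$. By Cramer's rule such a space has a rational basis $B$ of polynomial bit size, and so the projection $B(B^*B)^{-1}B^*$ and the weights \eqref{eq:weights} have polynomial bit size. A draw with such rational probabilities takes expected polynomial time with fair coins.
\end{remark}

\begin{remark}
Let $\rho$ be a positive probability measure on a finite set $X$, and let $(V_k)_k$ be any fixed nested subspaces of $L^2(X,\rho)$ with $\dim V_k=k$. Apply Algorithm~\ref{algo:pivot} to the spaces $\sqrt\rho\,V_k$. By \eqref{eq:interp}, the resulting sequence of points satisfies
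$$
\E\|u-I_ku\|_{L^2(\rho)}^2\leq(k+1)\min_{v\in V_k}\|u-v\|_{L^2(\rho)}^2\qquad\text{for all $u$ and all $k$.}
$$
This is the counterpart of the sequential scheme of \cite{M} with one evaluation per basis function. The difficulty of finding good nested interpolation points is discussed in \cite[Section 2.1]{CD}.
\end{remark}

\section{Faster sampling algorithms}
\label{sec:algos}
\noindent
Algorithm~\ref{algo:pivot} makes $n$ calls to Algorithm~\ref{algo:extend}, each of cubic cost. We first reduce the cost of a call, and then the number of calls made on the full set of rows.

\subsection{Sampling with delayed updates}
\noindent
The next lemma uses the standard device of applying rank-one updates in batches.

\begin{lemma}
\label{lem:lazy}
Suppose that $s\times s$ matrices are multiplied in $O(s^\omega)$ operations, with $2\leq\omega\leq3$. Then the cost in Corollary~\ref{cor:spaces} can be reduced to $O(n^{2+1/(4-\omega)})$. In particular it can be reduced to $O(n^{8/3})$.
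\end{lemma}
\begin{proof}
Fix $s\leq n$. On the indices outside $D$, store each of the two current projections in the form $R+\sum_{i=1}^jc_iz_iz_i^*$ with $j<s$, together with its diagonal. An iteration needs only the diagonal and one column. The column is formed in $O(ns)$ operations. By Lemma~\ref{lem:cond} it provides the next term of the sum, and the diagonal is then updated in $O(n)$ operations.

Whenever $j$ reaches $s$, add the sum to $R$ and reset $j=0$. This is a product of an $n\times s$ matrix by an $s\times n$ matrix, and takes $O((n/s)^2s^\omega)$ operations. The total is $O(n^2s+n^3s^{\omega-3})$, and we take $s=\lceil n^{1/(4-\omega)}\rceil$. By \cite{CW}, $s\times s$ matrices can be multiplied in $O(s^{2.38})$ operations, so $\omega=5/2$ is allowed.
\end{proof}

\subsection{Blockwise sequential sampling}
\noindent
The cost in Corollary~\ref{cor:spaces} does not depend on $\dim W-\dim V$. We can therefore select many pivots in one call, and order them afterwards by solving a smaller problem.

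Fix integers $b_0\geq b_1\geq\dots\geq b_d=1$. Algorithm~\ref{algo:block} takes an invertible matrix $A$ of size $m\leq b_0$. If $d=0$, there is only one row. Otherwise it divides the columns into consecutive blocks of $b_1$ columns, the last one possibly shorter. By successive calls to Algorithm~\ref{algo:extend}, it generates nested sets $S_c\sim\mu_{V_c}$ only for the indices $c$ that end a block. For each block $\{t+1,\ldots,c\}$ it then forms
\begin{equation}
\label{eq:block}
T:=S_c\setminus S_t,\qquad B:=\bigl((a_j-I_ta_j)(x)\bigr)_{x\in T,\ t<j\leq c},
\end{equation}
and orders $T$ as $x^{t+1},\ldots,x^c$ by a recursive call on $B$ with parameters $b_1,\ldots,b_d$.

\begin{lemma}
\label{lem:block}
Let $\beta:=b_0b_1\cdots b_{d-1}$. Algorithm~\ref{algo:block} returns an admissible order, and for any $k\in[m]$ and any fixed $u\in\K^X$,
\begin{equation}
\label{eq:blockbounds}
\E\|\ell_k\|^2\leq\beta^2,\qquad \E\,|(u-I_{k-1}u)(x^k)|^2\leq\beta\,\|u\|^2 .
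\end{equation}
\end{lemma}
\begin{proof}
We use induction on $d$. The case $d=0$ is trivial. Let $d\geq1$, put $\beta':=\beta/b_0$, and let $\{t+1,\ldots,c\}$ be the block that contains $k$. The Schur complement formula gives
$$
|\det A[S_k,[k]]|=|\det A[S_t,[t]]|\cdot|\det B[S_k\setminus S_t,\{t+1,\ldots,k\}]| .
$$
Taken at $k=c$, this shows that $B$ is invertible, so the recursive call is legitimate. By induction that call returns an order admissible for $B$, and the same identity shows that the full order is admissible for $A$.

For $t\leq j\leq c$, the space $W_j:=\{v\in V_j:v|_{S_t}=0\}$ is spanned by the vectors $a_i-I_ta_i$ with $t<i\leq j$. Its restriction to $T$ is thus the span of the first $j-t$ columns of $B$. We mark with a tilde the Lagrange functions and interpolation operators associated with $B$. The induction hypothesis applies to them conditionally on the sets generated before the recursive calls.

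The function $\ell_k$ belongs to $W_k$, so $\ell_k|_T=\tilde\ell_{k-t}$ by uniqueness of interpolation. It also belongs to $V_c$ and vanishes on $S_t$. Hence \eqref{eq:ext} gives $\|\ell_k\|^2\leq(c+\Theta(S_c))\|\tilde\ell_{k-t}\|^2$. Taking first the conditional expectation and then using Lemma~\ref{lem:moments}, we obtain
$$
\E\|\ell_k\|^2\leq\beta'^2\,\E\bigl(c+\Theta(S_c)\bigr)\leq\beta'^2\,c\,(m-c+1)\leq\beta^2 .
$$

Next let $r:=u-I_tu$. Since $I_tu\in V_{k-1}$, we have $u-I_{k-1}u=r-I_{k-1}r$. Since $r$ vanishes on $S_t$, its interpolant $I_{k-1}r$ belongs to $W_{k-1}$, and so $(I_{k-1}r)|_T=\tilde I_{k-1-t}(r|_T)$. The vector $r|_T$ is fixed under the conditioning. By the induction hypothesis and \eqref{eq:interp},
$$
\E\,|(u-I_{k-1}u)(x^k)|^2\leq\beta'\,\E\|r\|^2\leq\beta'(t+1)\|u\|^2\leq\beta\|u\|^2,
$$
because $t+1\leq m\leq b_0$.
\end{proof}

\begin{theorem}
\label{thm:fast}
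For any invertible $A\in\K^{n\times n}$, Algorithm~\ref{algo:block} with suitable parameters returns an admissible order with either of the following guarantees:
\begin{enumerate}
\item[{\rm (i)}] for any fixed integer $d\geq2$, and with classical matrix multiplication, it takes $O(n^{3+2/(3^d-1)})$ operations and $\E(g^2)\leq2n^{2d+1}$;
\item[{\rm (ii)}] with fast matrix multiplication, it takes $O(n^3)$ operations and $\E(g^2)\leq6n^{14/3}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $b_0=n$. Summing \eqref{eq:blockbounds} over the columns of $L$ and the entries of $U$ in \eqref{eq:LU} gives
\begin{equation}
\label{eq:gbeta}
\E(g^2)\leq n\beta^2+n^3\beta .
\end{equation}
At depth $i<d$ of the recursion, the matrices have sizes $m\leq b_i$ that add up to $n$. For each matrix, all the projections are computed in $O(m^3)$ operations as in Theorem~\ref{thm:main}. All the blocks \eqref{eq:block} are computed in $O(m^3)$ operations by block elimination. There are $\lceil m/b_{i+1}\rceil\leq2b_i/b_{i+1}$ calls to Algorithm~\ref{algo:extend}, each of cost $O(m^3)$. Depth $i$ therefore costs $O(nb_i^3/b_{i+1})$.

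Proof of (i): let $b_i:=\lceil n^{\gamma_i}\rceil$ with $\gamma_i:=1-(3^i-1)/(3^d-1)$. Then
$$
1+3\gamma_i-\gamma_{i+1}=3+\frac2{3^d-1},\qquad i=0,\ldots,d-1,
$$
which gives the cost. The growth bound follows from \eqref{eq:gbeta}, $\beta\leq n^d$ and $d+3\leq2d+1$.

Proof of (ii): let $d=2$ and $b_1:=\lceil n^{2/3}\rceil$. At depth zero there are $O(n^{1/3})$ calls, each of cost $O(n^{8/3})$ by Lemma~\ref{lem:lazy}. Depth one costs $O(nb_1^3)=O(n^3)$. Since $\beta\leq2n^{5/3}$, the bound \eqref{eq:gbeta} is at most $4n^{13/3}+2n^{14/3}$.
\end{proof}

\subsection{Comparison of the sampling algorithms}
\begin{itemize}
\item Algorithm~\ref{algo:pivot} reads the columns one at a time, as partial pivoting does. Every $S_k$ is an exact volume sample, and the growth is $O(n^2)$ in root mean square.
\item Algorithm~\ref{algo:block} reads the columns one block at a time, and $S_k$ is guaranteed to be a volume sample only at the ends of the outermost blocks. It trades a larger exponent in the growth for a cost close, or equal in order, to that of classical elimination.
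\item Neither algorithm exchanges columns. For both, $g$ can be checked in $O(n^3)$ operations, so repetition turns the bound in expectation into a certified one, as in Theorem~\ref{thm:main}(iv).
\end{itemize}

\section{Methods for adaptive (low-rank) approximation}
\label{sec:lowrank}
\noindent
Now let $A$ be any nonzero matrix with at most $n$ rows and columns, and with positive singular values $\sigma_1\geq\dots\geq\sigma_N$. Elimination with pivot rows $S_k$ and pivot columns $T_k$ leaves the residual
$$
R_k:=A-A[X,T_k]\,A[S_k,T_k]^{-1}A[S_k].
$$
The QR factorization with pivot columns $T_k$ leaves $A-\Pi_kA$, where $\Pi_k$ is the orthogonal projection onto the span of these columns. The quantity $\|A-\Pi_kA\|_F^2$ is also the trace of the residual of the Cholesky factorization of $A^*A$ with pivots $T_k$.

For a rank $k$ fixed in advance, the bounds \eqref{eq:lowrank} below are known from volume sampling, see \cite{DRVW,GS} for columns and \cite{ZO,CK} for rows and columns. When the rank is increased until a tolerance is met, one wants to keep the earlier pivots. The randomly pivoted Cholesky and LU methods do so. At $r=k$, the factors proved for them in \cite{CETW} and \cite{GW} are $2^k$ and $4^k$, in place of the factors $k+1$ and $(k+1)^2$ below. See \cite{E} for randomly pivoted Cholesky with $k>r$.

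\begin{theorem}
\label{thm:lowrank}
Given the singular value decomposition of $A$, one can generate row sets $S_1\subset\dots\subset S_N$ and column sets $T_1\subset\dots\subset T_N$, with $|S_k|=|T_k|=k$ and $O(n^3)$ operations per step, such that:
\begin{enumerate}
\item[{\rm (i)}] for any $k$, $\Pr(S_k=S,\ T_k=T)$ is proportional to $|\det A[S,T]|^2$;
\item[{\rm (ii)}] for any $1\leq k\leq N$ and $0\leq r\leq k$,
\begin{equation}
\label{eq:lowrank}
\E\|A-\Pi_kA\|_F^2\leq\frac{k+1}{k+1-r}\sum_{i>r}\sigma_i^2,
\qquad
\E\|R_k\|_F^2\leq\frac{(k+1)^2}{k+1-r}\sum_{i>r}\sigma_i^2 .
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
Proof of (i): put $\lambda_i:=\sigma_i^2$, and let $e_k$ now denote the $k$th elementary symmetric polynomial of $\lambda_1,\ldots,\lambda_N$. On the $k$-subsets of $[N]$ define $\nu_k(J):=e_k^{-1}\prod_{i\in J}\lambda_i$.

We first show that $(\nu_k,\nu_{k+1})$ is an ordered pair for $0\leq k<N$. Let $(D,C)$ be possible, $x\notin D$ and $j:=k-|C|$. Let $f_0,f_1,\ldots$ be the elementary symmetric polynomials of the $\lambda_i$ with $i\notin D\cup\{x\}$, and $f_{-1}:=0$. Then
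$$
p_x=\frac{\lambda_xf_{j-1}}{\lambda_xf_{j-1}+f_j},\qquad q_x=\frac{\lambda_xf_j}{\lambda_xf_j+f_{j+1}} .
$$
So $p_x\leq q_x$ is equivalent to $f_{j-1}f_{j+1}\leq f_j^2$, which follows from Newton's inequalities. All the $p_x$ and $q_x$ are found in $O(n^2)$ operations, by expanding the polynomial $\prod_{i\notin D}(1+\lambda_i\xi)$ and dividing it by each factor. Theorem~\ref{thm:coupling} thus provides nested sets $J_k\sim\nu_k$ with $O(n^3)$ operations per step.

Let $Y$ be the matrix of right singular vectors, so that $G:=A^*A=Y\operatorname{diag}(\lambda)Y^*$. Conditionally on $(J_k)_k$, apply Corollary~\ref{cor:spaces} successively to the spans of the columns $J_k$ of $Y$. This gives nested sets $T_k$, and by the Cauchy--Binet formula
\begin{equation}
\label{eq:lawT}
\Pr(T_k=T)=\sum_{|J|=k}\nu_k(J)\,|\det Y[T,J]|^2=\frac{\det G[T,T]}{e_k}.
\end{equation}
In particular, the columns $T_k$ of $A$ are linearly independent. Conditionally on $(T_k)_k$, apply Corollary~\ref{cor:spaces} successively to their spans, to obtain nested sets $S_k$. By \eqref{eq:vol} and \eqref{eq:lawT}, $\Pr(S_k=S,\ T_k=T)=|\det A[S,T]|^2/e_k$. Step $k$ of each construction uses only the first $k$ steps of the preceding one, so the three can be advanced together.

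Proof of (ii): the squared distance from $a_j$, $j\notin T$, to the span of the columns in $T$ is the ratio $\det G[T\cup\{j\},T\cup\{j\}]/\det G[T,T]$. Hence \eqref{eq:lawT} gives
$$
\E\|A-\Pi_kA\|_F^2\leq(k+1)\frac{e_{k+1}}{e_k}.
$$
Every $(k+1)$-subset of $[N]$ has at least $k+1-r$ elements larger than $r$, so $(k+1-r)e_{k+1}\leq e_k\sum_{i>r}\lambda_i$. This proves the first bound. The columns of $R_k$ are the errors of interpolation at $S_k$ in the range of $\Pi_k$. Applying \eqref{eq:interp} conditionally on $T_k$ gives $\E\|R_k\|_F^2\leq(k+1)\,\E\|A-\Pi_kA\|_F^2$, and the second bound follows.
\end{proof}

\section{Conclusions}
\label{sec:concl}
\noindent
A row order with polynomial growth can be computed for every invertible matrix in randomized polynomial time, and even with $O(n^3)$ operations. The reason is that a volume sample can be enlarged exactly, by a sequence of biased steps whose biases cancel.

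Three questions are not settled here. We do not know a deterministic polynomial-time rule with polynomial growth. The best possible growth lies between the order $n$ forced by Hadamard matrices, see \cite{SU}, and the order $n^2$ of Theorems~\ref{thm:old} and~\ref{thm:main}. Finally, the selection of the pivots has been analysed in exact arithmetic, and we have neither analysed nor tested it in floating point.

\appendix
\section{Algorithms}

\begin{algorithm}[H]\small
\caption{Extension of a sample}
\label{algo:extend}
\begin{algorithmic}
\REQUIRE an ordered pair $(\mu,\nu)$, a set $S$ with $\mu(S)>0$
\ENSURE $S'\supseteq S$, with $S'\sim\nu$ if $S\sim\mu$
\STATE $D\gets\emptyset$; compute $(p_x)_x$, $(q_x)_x$ and $F$ from \eqref{eq:marg} with $C=\emptyset$
\WHILE{$F\neq\emptyset$}
\IF{$p_y=q_y$ for some $y\in F$}
\STATE $x\gets$ the first such $y$
\ELSE
\STATE Draw $x\in F$ with probability proportional to $q_x(1-q_x)/(q_x-p_x)$
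\ENDIF
\STATE $D\gets D\cup\{x\}$; update $(p_y)_y$, $(q_y)_y$ and $F$ with $C=S\cap D$ \quad (for subspaces, use Lemma~\ref{lem:cond})
\ENDWHILE
\STATE $S'\gets\{x:q_x=1\}$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]\small
\caption{Sequential volume pivoting}
\label{algo:pivot}
\begin{algorithmic}
\REQUIRE an invertible matrix with columns $a_1,\ldots,a_n$
\ENSURE an admissible order $x^1,\ldots,x^n$ of the rows
\STATE $S_0\gets\emptyset$, $P_0\gets0$
\FOR{$k=1$ to $n$}
\STATE $v\gets a_k-P_{k-1}a_k$, \quad $P_k\gets P_{k-1}+vv^*/(v^*v)$
\STATE $S_k\gets$ output of Algorithm~\ref{algo:extend} for $(\mu_{V_{k-1}},\mu_{V_k})$ and $S_{k-1}$, run on copies of $P_{k-1}$ and $P_k$
\STATE $x^k\gets$ the element of $S_k\setminus S_{k-1}$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]\small
\caption{Blockwise sequential volume pivoting}
\label{algo:block}
\begin{algorithmic}
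\REQUIRE integers $b_0\geq\dots\geq b_d=1$, an invertible matrix of size $m\leq b_0$
\ENSURE an admissible order $x^1,\ldots,x^m$ of the rows
\IF{$d=0$}
\STATE $x^1\gets$ the only row
\ELSE
\STATE $S_0\gets\emptyset$; $c_i\gets\min(ib_1,m)$ for $i=0,\ldots,\lceil m/b_1\rceil$
\FOR{$i=1$ to $\lceil m/b_1\rceil$}
\STATE $S_{c_i}\gets$ output of Algorithm~\ref{algo:extend} for $(\mu_{V_{c_{i-1}}},\mu_{V_{c_i}})$ and $S_{c_{i-1}}$
\ENDFOR
\FOR{$i=1$ to $\lceil m/b_1\rceil$}
\STATE Form $B$ as in \eqref{eq:block} with $t=c_{i-1}$ and $c=c_i$
\STATE $(x^{t+1},\ldots,x^c)\gets$ output of Algorithm~\ref{algo:block} for $b_1,\ldots,b_d$ and $B$
\ENDFOR
\ENDIF
\end{algorithmic}
\end{algorithm}

\end{document}
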